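\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BD}{\mathbb D}
\newcommand{\BF}{\mathbb F}
\newcommand{\BM}{\mathbb M}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BX}{\mathbb X}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\sV}{\mathsf V}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
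\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the Drinfeld moduli problem and its period morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $F$ be a $p$-adic field and $D$ the central division algebra over $F$ of
invariant $1/n$, where $n\geq 2$. Drinfeld \cite{D} showed that special formal
$O_D$-modules, rigidified by a quasi-isogeny of height zero, are parametrized
by Deligne's formal model $\hat\Omega^n_F$ of the complement of the rational
hyperplanes in $\BP^{n-1}_F$. In his moduli problem, $O_F$ acts on the Lie
algebra through a single embedding of $F$. Rapoport and Zink \cite{RZ}
introduced a moduli problem $\CM_r$ in which any of the other embeddings may
occur as well, with full multiplicity. They conjectured that
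\begin{equation}\label{e:main}
 \CM_r\simeq\hat\Omega^n_F\,\hat\otimes_{O_F}O_{\breve E},
\end{equation}
where $E$ is the reflex field, and proved this when $F/\BQ_p$ is unramified.
For general $F$, their main theorem says that $\CM_r$ is flat, $p$-adic and
normal, and has the predicted special and generic fibers. The special fiber and
the unramified case are treated with displays. The generic fiber is treated,
following Scholze, with vector bundles on the Fargues--Fontaine curve.

The conjecture has since been proved in two ways. Scholze
\cite[\S25.4]{SW} uses moduli spaces of local shtukas. Luo, Mihatsch and Zhang
\cite{LMZ} extend the contracting functor of Kudla, Rapoport and Zink \cite{KRZ}
to an equivalence between two categories of $p$-divisible groups, using the
classification of formal $p$-divisible groups by displays. Both proofs identify
$\CM_r$ with Drinfeld's moduli space and then invoke Drinfeld's theorem, which
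is itself a substantial result. Its original proof rests on Cartier theory
over general rings, comp.\ \cite{BC}. Bartling \cite{B} treats $n=2$ by
displays. Vanhaecke \cite{V} recently gave a proof for all $n$ which uses the
classification of $p$-divisible groups over $O_C$ and a theorem of Louren\c co
and Scholze on normal formal schemes.

In this paper we prove \eqref{e:main} directly, for all $F$ and $r$. About
$p$-divisible groups we use only Dieudonn\'e modules over a field, the
Dieudonn\'e crystal with the Grothendieck--Messing theorem, and the
representability results of \cite[Ch.~2]{RZbook}. We need no displays, Cartier
theory or perfectoid geometry, and no result of \cite{RZ}. \emph{Nor do we use
Drinfeld's theorem}, which is reproved as a special case.

The argument runs as follows. The special fiber of $\CM_r$ is reduced, and its
irreducible components $Z_\eta$ are indexed by the classes of lattices $\eta$ in
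$V=F^n$. The crystal attaches to each $v\in V$ a period $\lambda(v)$, which is a
section of a line bundle on $\CM_r$ with $p$ inverted. To obtain a morphism to
$\hat\Omega^n_F$ one has to know the order of $\lambda(w)/\lambda(v)$ along
$Z_\eta$. The main observation is that symmetry determines this order: the group
$\GL(\eta)$ preserves $Z_\eta$ and is transitive on $\eta\smallsetminus\pi\eta$.
No period has to be computed, and this is why the ramification of $F$ causes no
difficulty. The morphism so obtained is finite because the $Z_\eta$ are proper
and their strata contain no complete curves. It has degree one because the Tate
module has rank one over $O_D$. Since $\hat\Omega^n_F\hat\otimes O_{\breve E}$
is normal, it is an isomorphism.

The preparatory steps are known in substance, and we include their proofs.
Critical indices are due to Drinfeld. The description of the Hodge filtration in
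Lemma~\ref{l:eis} is in \cite{RZ} in characteristic $p$ and in \cite{LMZ} in
general. The rescaling of the Verschiebung comes from \cite{RZ}, and the local
model argument from \cite[Ch.~3]{RZbook}. For the relation of the $Z_\eta$ to
Deligne--Lusztig varieties see \cite{Ge,V}. The injectivity of the period
morphism is an instance of the description of its fibers in
\cite[Ch.~5]{RZbook}, and is used in \cite[\S6]{RZ} and \cite{V}. The closest
work in outline is \cite{V}, where, for Drinfeld's own moduli problem, the two
fibers are identified separately and then matched under specialization. What we
believe to be new is the use of the group action in Lemmas~\ref{l:unit}
and~\ref{l:order}, together with the finiteness argument that it makes possible.
These remove the need to determine the image of the period morphism in advance,
or to compare specialization maps. Unlike \cite{LMZ}, we obtain no general
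equivalence of categories.

The paper is organized as follows. Section~\ref{s:formu} states the theorem and
the results that we quote. Sections~\ref{s:eis}--\ref{s:special} describe in turn
the Hodge filtration, the geometric points, the local rings and the special
fiber. Section~\ref{s:period} treats the periods, and section~\ref{s:proof}
completes the proof. The Lubin--Tate variant is deduced in section~\ref{s:LT}.

\section{Formulation of the main result}\label{s:formu}

Let $d=[F:\BQ_p]=ef$, let $q=p^f$ be the order of the residue field, and let
$\pi$ be a uniformizer of $F$. Fix an embedding $\varphi_0\colon F\to\bar\BQ_p$
and a set $A$ of embeddings not containing $\varphi_0$. Put $r_{\varphi_0}=1$,
$r_\varphi=n$ for $\varphi\in A$, and $r_\varphi=0$ otherwise. The reflex field
$E$ is the fixed field of the stabilizer of $r$ in
$\mathrm{Gal}(\bar\BQ_p/\BQ_p)$. Through $\varphi_0$ we have
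$F\subset\breve F\subset\breve E$, where the breve denotes the completed maximal
unramified extension. We write $O=O_{\breve E}$, with uniformizer $\varpi$ and
residue field $k$, and $\tau$ for the Frobenius of $\breve F/F$. With
$\tilde F\subset\breve F$ the extension of $F$ of degree $n$, we have
\[
 O_D=O_{\tilde F}[\Pi],\qquad \Pi^n=\pi,\qquad
 \Pi x=\tau(x)\Pi\quad(x\in O_{\tilde F}).
\]

Let $F^t\subset F$ and $\tilde F^t\subset\tilde F$ be the maximal subfields
unramified over $\BQ_p$. Their embeddings into $\bar\BQ_p$ are denoted by $\psi$
and $\tilde\psi$, and $\psi_0=\varphi_0|_{F^t}$. Let $A_\psi$ be the set of
$\varphi\in A$ extending $\psi$, and put $a_\psi=|A_\psi|$, $a=|A|$. Setting
$T=\pi\otimes1$, we have
\[
 O_F\otimes_{\BZ_p}O=\prod_\psi O[T]/(Q_\psi),\qquad
 Q_\psi=\prod_{\varphi|\psi}(T-\varphi(\pi)).
\]
Let $\alpha$ be the element of this ring with components
$Q_{A_\psi}=\prod_{\varphi\in A_\psi}(T-\varphi(\pi))$. Let $J$ be the kernel of
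the multiplication $O_F\otimes_{\BZ_p}O\to O$. Its $\psi_0$-component is generated by
$T-\varphi_0(\pi)$, and its other components are unit ideals.

Let $S$ be an $O$-scheme on which $p$ is locally nilpotent, and $X$ a
$p$-divisible group of height $n^2d$ over $S$ with an action of $O_D$. The
Kottwitz, rank and Eisenstein conditions are
\begin{gather}
 \mathrm{char}(x\mid\Lie X)=\prod\nolimits_\varphi
 \varphi(\mathrm{chard}(x))^{r_\varphi}\quad\text{for all }x\in O_D,\tag{K}\\
 \rank\Lie_{\tilde\psi}X=\sum\nolimits_{\varphi|\psi}r_\varphi
 \quad\text{for all }\psi\text{ and all }\tilde\psi|\psi,\tag{R}\\
 \alpha J\cdot\Lie X=0,\qquad
 \textstyle\bigwedge^{n+1}(\alpha\mid\Lie X)=0.\tag{E}
\end{gather}
Here $\mathrm{chard}$ is the reduced characteristic polynomial, and
$\Lie_{\tilde\psi}X$ is the $\tilde\psi$-eigenspace of $O_{\tilde F^t}$. Written
out in components, (E) gives the three Eisenstein conditions of
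\cite[\S2]{RZ}. Condition (K) implies (R): take for $x$ a root of unity of order
$q^n-1$ in $\tilde F$, so that the $\tilde\psi(x)$ are distinct in $k$.

\begin{definition}
We call $X$ \emph{$r$-special} if it satisfies (R) and (E). Fix an $r$-special
$\BX$ over $k$. Then $\CM(S)=\CM_r(S)$ is the set of isomorphism classes of
pairs $(X,\rho)$, with $X$ an $r$-special group over $S$ and
$\rho\colon X_{\bar S}\to\BX_{\bar S}$ an $O_D$-linear quasi-isogeny of height
zero over $\bar S=S\otimes_Ok$.
\end{definition}

We will see in Corollary~\ref{c:kott} that (K) holds on $\CM$. Hence one gets the
same functor by imposing (K) and (E); both definitions occur in \cite{RZ}. The case
$A=\emptyset$ is Drinfeld's moduli problem.

\begin{theorem}\label{t:main}
For every $F$ and $r$ there is an isomorphism of formal schemes over $\Spf O$,
\[
 \CM_r\simeq\hat\Omega^n_F\,\hat\otimes_{O_F}O .
\]
In particular, $\CM_r$ is flat and $\pi$-adic with normal completed local rings,
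and its special and generic fibers are those of the right hand side.
\end{theorem}

This is Conjecture~2.6 of \cite{RZ}, and it contains Theorems~2.7 and~2.8 of that
paper. Besides general algebraic geometry, the proof uses the following.

\smallskip
\noindent(a) \emph{Dieudonn\'e theory} \cite{Me,BBM}. A $p$-divisible group $X$
over a ring $R$ in which $p$ is nilpotent has a covariant crystal $\BD(X)$,
compatible with base change, and there is an exact sequence of locally free
modules $0\to\Fil\to\BD(X)_R\to\Lie X\to0$. For a surjection $R'\to R$ with
nilpotent divided powers, lifting $X$ amounts to lifting $\Fil$ to a direct
summand of $\BD(X)_{R'}$, and a homomorphism lifts if and only if it respects the
lifted filtrations. Quasi-isogenies lift uniquely along nilpotent thickenings.
Over a perfect field $k'$, the functor $X\mapsto M=\BD(X)_{W(k')}$ is the
classical equivalence with Dieudonn\'e modules, and $\Fil=\sV M/pM$, where $\sV$
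is the Verschiebung.

\smallskip
\noindent(b) \emph{Representability} \cite[2.9, 2.16, 2.32]{RZbook}. The functor
of all $p$-divisible groups with a quasi-isogeny to $\BX$ is a formal scheme,
locally formally of finite type, whose reduced subscheme has projective
irreducible components. The locus where a quasi-isogeny is an isogeny is closed.
It follows that $\CM$ is a closed formal subscheme of this formal scheme over
$\Spf O$, so that every irreducible closed subset of $\CM_\red$ is projective
over $k$.

\smallskip
\noindent(c) \emph{The construction of $\hat\Omega^n_F$} (\cite{Mu},
\cite[Ch.~3]{RZbook}). Let $V$ be an $F$-vector space of dimension $n$. A
\emph{simplex} $\Delta$ is a set of lattices in $V$ forming a chain
$\dots\subsetneq\eta_j\subsetneq\eta_{j+1}\subsetneq\cdots$ with
$\eta_{j+s}=\pi^{-1}\eta_j$. Its $s$ homothety classes are its \emph{vertices}.
An $S$-point of $\hat\Omega_\Delta$ is an isomorphism class of commutative
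diagrams
\[
\begin{array}{ccccccc}
 \cdots&\subset&\eta_j&\subset&\eta_{j+1}&\subset&\cdots\\
 &&\downarrow&&\downarrow\\
 \cdots&\to&\CL_j&\to&\CL_{j+1}&\to&\cdots
\end{array}
\]
with a chain of invertible $\CO_S$-modules in the bottom row and $O_F$-linear
vertical maps, periodic with respect to $\pi\colon\eta_{j+s}\simeq\eta_j$, such
that every $v\in\eta_j\smallsetminus\eta_{j-1}$ generates $\CL_j$. For
$\Delta'\subset\Delta$, the functor $\hat\Omega_{\Delta'}$ is the open part of
$\hat\Omega_\Delta$ where $\CL_j\to\CL_{j+1}$ is bijective for all
$\eta_j\notin\Delta'$. Gluing, with
$\hat\Omega_\Delta\cap\hat\Omega_{\Delta'}=\hat\Omega_{\Delta\cap\Delta'}$, gives
the separated formal scheme $\hat\Omega=\hat\Omega^n_F\hat\otimes_{O_F}O$. For
maximal $\Delta$ we have $\hat\Omega_\Delta=\Spf R_\Delta$, where $R_\Delta$ is the
$p$-adic completion of $O[t_1,\dots,t_n,u^{-1}]/(t_1\cdots t_n-\pi)$ for a
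polynomial $u$ with $u(0)=1$. This is a normal domain of dimension $n$.

\section{The Eisenstein conditions}\label{s:eis}

A module $H$ over $O_D\otimes_{O_F}O_{\breve F}$ is $\BZ/n$-graded: $H_i$ is the
part on which $O_{\tilde F}\subset O_D$ acts through $\tau^{-i}$. The operator
$\Pi$ has degree one. For an $O$-algebra $R$, we call an
$O_D\otimes_{O_F}R$-module $L$ \emph{special} if each $L_i$ is an invertible
$R$-module.

Let $P$ be an $O_D\otimes_{\BZ_p}R$-module which is locally free of rank $n$ over
$O_{\tilde F}\otimes_{\BZ_p}R$. The values of $\BD(X)$, for $X$ of height $n^2d$
with $O_D$-action, are of this kind. Indeed, by Nakayama's lemma and a count of
ranks it is enough to consider the Dieudonn\'e module at a geometric point. This
is torsion free over $O_{\tilde F}\otimes W(k')$, a product of discrete valuation
rings, and its components have equal rank because $\sV$ permutes them
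transitively after inverting $p$.

\begin{lemma}\label{l:eis}
Multiplication by $\alpha$ identifies $H=P/JP$ with $\alpha P/\alpha JP$. Consider the
$O_D\otimes R$-submodules $\Fil\subset P$ for which $P/\Fil$ is locally free over $R$ and
satisfies {\rm(R)} and {\rm(E)}. They all satisfy
$\alpha JP\subset\Fil\subset\alpha P$, and $\Fil\mapsto L=\alpha P/\Fil$ is a
bijection onto the set of special quotients of $H$.
\end{lemma}

\begin{proof}
The polynomials $Q_{A_\psi}$ and $(T-\varphi_0(\pi))Q_{A_{\psi_0}}$ are monic
divisors of $Q_\psi$ and $Q_{\psi_0}$ respectively. This gives the first
assertion, and shows that $(P/\alpha P)_{\tilde\psi}$ is locally free of rank
$na_\psi$. Thus $P/\alpha P$ has rank $m=an^2$.

Suppose that $P/\Fil$ is locally free and satisfies (R), so that its rank is
$m+n$. The maps
\[
 \alpha\colon P/\Fil\to P/\Fil\qquad\text{and}\qquad\Fil\to P/\alpha P
\]
have the same cokernel. Its $(m-1)$-st Fitting ideal is generated by the
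$(n+1)$-minors of the first map, and also by the entries of the second. Hence
$\bigwedge^{n+1}\alpha=0$ on $P/\Fil$ if and only if $\Fil\subset\alpha P$. (For
$m=0$ both conditions hold trivially.) So, given (R), condition (E) says
$\alpha JP\subset\Fil\subset\alpha P$. For any submodule in this range, the exact
sequence
\begin{equation}\label{e:lie}
 0\to L\to P/\Fil\to P/\alpha P\to0
\end{equation}
shows that $P/\Fil$ is locally free and satisfies (R) exactly when $L$ is special.
\end{proof}

From now on $H$ and $L$ denote the modules attached to an $r$-special group $X$
over $R$ by taking $P=\BD(X)_R$. They define vector bundles on $\CM$.

\section{Dieudonn\'e modules}\label{s:points}

For a perfect $k$-algebra $R$ put $W_F(R)=O_F\otimes_{O_{F^t},\psi_0}W(R)$. It
carries the automorphism $\tau=1\otimes\sigma^f$, where $\sigma$ is the Frobenius
of $W(R)$. For two lattices we write $[\Lambda:\Lambda']$ for the length of
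$\Lambda/\Lambda''$ minus that of $\Lambda'/\Lambda''$, with $\Lambda''$ any common
sublattice.

Let $k'\supset k$ be algebraically closed. Let $M=\bigoplus M_\psi$ be the
Dieudonn\'e module of a group $X$ of height $n^2d$ with $O_D$-action over $k'$,
and $N=M[1/p]$. On $M_\psi/pM_\psi$ the element $\alpha$ acts as $\pi^{a_\psi}$.
By Lemma~\ref{l:eis}, $X$ is $r$-special if and only if
\begin{equation}\label{e:V}
\begin{aligned}
 \pi^{-a_\psi}\sV M_{\sigma\psi}&=M_\psi&&\text{for }\psi\ne\psi_0,\\
 \pi^{-a_{\psi_0}}\sV M_{\sigma\psi_0}&\subset M_{\psi_0}
 &&\text{with colength one in each degree.}
\end{aligned}
\end{equation}
Conversely, an $O_D$-stable lattice $M\subset N$ satisfying \eqref{e:V} has
$pM\subset\sV M\subset M$, since $a_\psi\le e$ and $a_{\psi_0}<e$, and so is a
Dieudonn\'e module. The first line of \eqref{e:V} expresses all $M_\psi$ in terms
of $M_{\psi_0}=\bigoplus_{i\in\BZ/n}M_i$. The operator $\sV_F=\pi^{-a}\sV^f$ on
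$N_{\psi_0}$ is $\tau^{-1}$-linear of degree one, and the second line says that
$\sV_FM_{i-1}\subset M_i$ has colength one. The quotient is $L_i$.

Let $X$ be $r$-special. In the $n$-dimensional space $N_0=M_0[1/p]$ consider the
lattices $\Lambda_i=\Pi^{-i}M_i$ for $i\in\BZ$, and the $\tau$-linear bijection
$\beta=\sV_F^{-1}\Pi$. Then
\[
 \Lambda_{i-1}\subset\Lambda_i,\qquad\Lambda_{i+n}=\pi^{-1}\Lambda_i,\qquad
 L_i\simeq\Lambda_i/\beta^{-1}\Lambda_{i-1},
\]
and $\Pi\colon L_i\to L_{i+1}$ is induced by the inclusion. The number
$c=[\Lambda:\beta^{-1}\Lambda]$ is the same for all lattices $\Lambda$, so
$[\Lambda_i:\Lambda_{i-1}]=1-c$ for all $i$. Summing over a period gives $c=0$.
This has two consequences. First, $H/\Pi H$ is one-dimensional in each degree.
Hence $H=M_{\psi_0}/\pi M_{\psi_0}$ is cyclic, and by a count of dimensions
\begin{equation}\label{e:free}
 H\text{ is free of rank one over }O_D\otimes_{O_F}k'.
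\end{equation}
Second, $\Pi L_i=0$ if and only if $\beta\Lambda_i=\Lambda_i$. Such an index $i$
is called \emph{critical}. There is at least one, since $\Pi^nL=0$.

Apply this to $\BX$, and from now on let $N$ be the isocrystal of $\BX$. As
$\beta$ fixes a lattice, it has slope zero. So $N_0=V\otimes_F\breve F$ and
$\beta=1\otimes\tau$, where $V=N_0^{\beta}$ has dimension $n$ over $F$. We use this
$V$ in (c). For a lattice $\Lambda$ in $V\otimes_{O_F}W_F(k')$ put
$\deg\Lambda=[\Lambda:\Lambda_0(\BX)\otimes W_F(k')]$. An $O_D$-linear
quasi-isogeny $X\to\BX_{k'}$ makes the $\Lambda_i$ of $X$ into such lattices, and
its height is $-nf\deg\Lambda_0$. We have proved:

\begin{proposition}\label{p:points}
The set $\CM(k')$ is the set of chains $(\Lambda_i)_{i\in\BZ}$ of lattices in
$V\otimes_{O_F}W_F(k')$ with
\[
 \deg\Lambda_i=i,\qquad\Lambda_{i+n}=\pi^{-1}\Lambda_i,\qquad
 \Lambda_i\subset\Lambda_{i+1}\cap\tau\Lambda_{i+1}.
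\]
The index $i$ is critical if and only if $\tau\Lambda_i=\Lambda_i$, that is,
$\Lambda_i=\eta\otimes W_F(k')$ for a lattice $\eta\subset V$.\qed
\end{proposition}

For $x\in\CM_\red$, the lattices $\eta$ which occur in this way at a geometric
point over $x$ form a simplex $\Delta_x$. Its vertices correspond to the critical
indices modulo $n$.

Let $G=\{g\in\GL(V)\mid\det g\in O_F^\times\}$. Transport by $\Pi$ and $\sV$
extends $g\in G$ from $N_0$ to a $D$-linear automorphism of the isocrystal $N$,
that is, to a quasi-isogeny of $\BX$, and this has height zero. Hence $G$ acts on
$\CM$ by $(X,\rho)\mapsto(X,g\rho)$. On chains this is the evident action.

\section{The local structure}\label{s:local}

\begin{proposition}\label{p:local}
Let $x\in\CM(k)$, and let $s$ be the number of vertices of $\Delta_x$. Then
\[
 \hat\CO_{\CM,x}\simeq O[[t_1,\dots,t_n]]/(t_1\cdots t_s-\pi).
\]
In particular this ring is a normal domain of dimension $n$, flat over $O$.
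\end{proposition}

\begin{proof}
Let $\BM$ be the $O$-scheme of special quotients $L$ of $O_D\otimes_{O_F}O$.
Consider the open part where the components $\ell_i$ of the image of $1$ generate
the $L_i$. Writing $\Pi\ell_i=t_i\ell_{i+1}$ identifies it with
$\Spec O[t_i\mid i\in\BZ/n]/(\prod t_i-\pi)$. By \eqref{e:free} we can choose a
generator $h$ of $H_x$ with non-zero image in every $L_{i,x}$, as these are
non-empty open conditions on $h$. It defines a point $y$ of this open part, and
$t_i(y)=0$ exactly for critical $i$. After absorbing the product of the invertible
$t_i$ into a critical one, we see that $R'=\hat\CO_{\BM,y}$ has the stated form.

It remains to compare $R'$ with $R=\hat\CO_{\CM,x}$. Over
$R_1=R/(\mathfrak m_R^2,\varpi)$ the crystal identifies $H$ with
$H_x\otimes_kR_1$. Lift $h\otimes1$ to a basis of $H$ over $O_D\otimes_{O_F}R$.
Then $L$ defines a homomorphism $R'\to R$. Let $C\to C_0$ be a small extension of
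artinian local $O$-algebras with residue field $k$, and let $R\to C_0$ be a local
$O$-homomorphism. By (a) and Lemma~\ref{l:eis}, its lifts to $C$ correspond to the
special quotients of $\BD(X_{C_0})_C/J$ which lift $L$. Once the basis is lifted,
these correspond to the lifts of $R'\to C_0$. For $k[\epsilon]\to k$ and the
constant lift of the basis, this bijection is the tangent map of $R'\to R$. In
general it shows that $R\to C_0$ lifts whenever $R'\to C_0$ does, and the two sets
of lifts are then torsors under the same tangent space. So $R'\to R$ is formally
\'etale, hence an isomorphism.
\end{proof}

\begin{corollary}\label{c:kott}
The Kottwitz condition {\rm(K)} holds on $\CM$.
\end{corollary}

\begin{proof}
It suffices to check (K) over each $\hat\CO_{\CM,x}$, hence over an algebraic
closure of its fraction field, which has characteristic zero. There
\eqref{e:lie} shows that the $\varphi$-eigenspace of $F$ in $\Lie X$ has dimension
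$nr_\varphi$. It is therefore the sum of $r_\varphi$ copies of the simple module
of the matrix algebra obtained from $D$ by base change along $\varphi$.
\end{proof}

\section{The special fiber}\label{s:special}

Let $\eta\subset V$ be a lattice and $\bar\eta=\eta/\pi\eta$. Let $Y$ be the
projective variety of complete flags $0=U_0\subset\dots\subset U_n=\bar\eta\otimes k$
with $U_j\subset\tau U_{j+1}$ for all $j$, where $\tau$ is the $q$-Frobenius. It
is a closed Deligne--Lusztig variety of Coxeter type. A \emph{stratum} of $Y$ is
the locally closed subset where the $\BF_q$-rational members of the flag form a
given partial flag. In the \emph{open stratum}, only $U_0$ and $U_n$ are rational.

\begin{lemma}\label{l:DL}
Each stratum has an injective morphism to an affine variety. The variety $Y$ is
irreducible of dimension $n-1$, and the open stratum is dense.
\end{lemma}

\begin{proof}
If $U_{j+1}$ is not rational, then $U_j=U_{j+1}\cap\tau U_{j+1}$, and so $U_j$
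contains every rational vector of $U_{j+1}$. Let $U_b\subset U_c$ be consecutive
rational members. It follows that $U_{c-1}$ determines the members between them,
and that the hyperplane $U_{c-1}/U_b$ of $U_c/U_b$ contains no non-zero rational
vector. Such hyperplanes form a non-empty affine open subset of $\BP^{c-b-1}$. Thus
a stratum with $s+1$ rational members maps injectively, on points with values in
any algebraically closed field, to an irreducible affine variety of dimension
$n-s$.

Given $U_{j-1}\subset\tau U_j$, the condition $U_j\subset\tau U_{j+1}$ is the
vanishing of $U_j/U_{j-1}\to U_n/\tau U_{j+1}$, which is locally $n-1-j$
equations. Hence every component of $Y$ has dimension at least
$\binom n2-\binom{n-1}2=n-1$. Its generic point must then lie in the stratum with
$s=1$, and map to the generic point of the affine variety. By injectivity there is
at most one component. Finally, $Y$ is not empty, since it contains the rational
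flags.
\end{proof}

Put $Z_\eta=\{x\in\CM_\red\mid\eta\in\Delta_x\}$. This depends only on the
homothety class of $\eta$, and $gZ_\eta=Z_{g\eta}$ for $g\in G$.

\begin{proposition}\label{p:comp}
The set $Z_\eta$ is closed, and is an irreducible projective variety of dimension
$n-1$. At its generic point the simplex $\Delta_x$ has a single vertex. A closed
subset of $Z_\eta$ on which $\Delta_x$ is constant is finite.
\end{proposition}

\begin{proof}
Let $\Spec R\to\CM$ be a morphism with $R$ perfect. Evaluating the crystal on
$W(R)$ and applying $\rho$, we obtain finitely generated submodules
$\Lambda_j\subset V\otimes W_F(R)$ which specialize to the lattices of
Proposition~\ref{p:points}. Let $i=\deg\eta$. A point lies in $Z_\eta$ exactly when
the specialization of $\Lambda_i$ is contained in $\eta\otimes W_F(k')$. Write the
coordinates of generators of $\Lambda_i$, in a basis of $\eta$, as
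$\sum_m[c_m]\pi^m$ with $c_m\in R$. The condition is that all $c_m$ with $m<0$
vanish. Taking for $\Spec R$ the perfections of the affine opens of $\CM_\red$,
we see that $Z_\eta$ is closed.

If $\Spec R$ maps into $Z_\eta$, these $c_m$ are zero in $R$. For $0\le j\le n$
the map $\Lambda_{i-n+j}\to\bar\eta\otimes R$ then has rank $j$ at every point,
so its image is a direct summand, $R$ being reduced. These images define a
morphism $\gamma\colon Z_\eta^{\rm perf}\to Y$. By Proposition~\ref{p:points} it is
bijective on $k'$-points for all $k'$, hence bijective. Let $Z'\subset Z_\eta$ be
the closure of the point over the generic point of $Y$. By (b) it is projective.
Perfection is a universal homeomorphism, so $\gamma$ is a closed map on
$Z'^{\rm perf}$, and its image is $Y$. Hence $Z'=Z_\eta$ and $\gamma$ is a
homeomorphism. It carries the subsets of $Z_\eta$ with given $\Delta_x$ to the
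strata. Everything now follows from Lemma~\ref{l:DL}, since a projective variety
which injects into an affine one is finite.
\end{proof}

\begin{corollary}\label{c:adic}
The formal scheme $\CM$ is $\varpi$-adic and flat over $O$. Its special fiber is
reduced, and its irreducible components are the $Z_\eta$, one for each homothety
class of lattices.
\end{corollary}

\begin{proof}
The $Z_\eta$ cover $\CM_\red$, and by Proposition~\ref{p:comp} they are its
irreducible components, without repetition. Let $x$ and $s$ be as in
Proposition~\ref{p:local}, and consider the surjection
$\hat\CO_{\CM,x}/\varpi\to\hat\CO_{\CM_\red,x}$. The source is reduced of dimension
$n-1$ and has $s$ minimal primes. The target has at least $s$ primes with quotient
of dimension $n-1$, because $x$ lies on $s$ of the $Z_\eta$. So the kernel lies in
every minimal prime, and is zero. Hence $\varpi$ generates the ideal of
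$\CM_\red$. Flatness follows from Proposition~\ref{p:local}.
\end{proof}

\section{The period morphism}\label{s:period}

Let $\Spf B\subset\CM$ be an affine open. By Corollary~\ref{c:adic}, $B$ is a
$p$-adic ring and $B[1/p]$ is an affinoid algebra. The quasi-isogeny $\rho$ lifts
from $B/\varpi$ to $B/p$, and so identifies $\BD(X)_B[1/p]$ with
$N\otimes_{W(k)}B$. Dividing by $J$ and taking degree zero, we get
$H_0[1/p]=V\otimes_FB[1/p]$. The quotient $H_0\to L_0$ therefore gives a surjection
of sheaves on $\CM$,
\[
 \lambda\colon V\otimes_F\CO_\CM[1/p]\longrightarrow L_0[1/p].
\]
The action of $g\in G$ changes only $\rho$. Hence $g^*L_0=L_0$ and
\begin{equation}\label{e:equi}
 g^*\lambda(v)=\lambda(g^{-1}v),\qquad v\in V .
\end{equation}
For a finite extension $K$ of $\breve E$ and $x\in\CM(O_K)$, we write $\lambda_x$
for the fiber of $\lambda$. Its kernel is a hyperplane in $V\otimes_FK$, the
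\emph{period} of $x$.

\begin{lemma}\label{l:inj}
A point of $\CM(O_K)$ is determined by its period.
\end{lemma}

\begin{proof}
Let $(X,\rho)$ and $(X',\rho')$ have the same period. Since $\Pi$ is invertible
over $K$, the period determines $\Ker(H\to L)\otimes K$, and hence, by
Lemma~\ref{l:eis}, the Hodge filtration in $N\otimes K$. Lift $\rho'^{-1}\rho$ to
$O_K/p^2$, and choose $m$ such that $p^m\rho'^{-1}\rho$ is a homomorphism there. The
induced map $\BD(X)_{O_K}\to\BD(X')_{O_K}$ respects the Hodge filtrations, as this
can be checked over $K$. The divided powers on $(p^2)$ are topologically
nilpotent, also for $p=2$. So by (a) we obtain an $O_D$-linear isogeny
$u\colon X\to X'$ whose kernel has the same order as $X[p^m]$.

The Tate module of $X$ is torsion free of rank $n^2d$ over $\BZ_p$, hence free of
rank one over $O_D$. Thus $X_K(\bar K)\simeq D/O_D$, and a finite submodule of
$D/O_D$ is determined by its order. Therefore $\Ker u=X[p^m]$ over $K$, and by
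flatness over $O_K$. Then $p^{-m}u$ is an isomorphism
$(X,\rho)\simeq(X',\rho')$.
\end{proof}

\begin{lemma}\label{l:unit}
For $0\ne v\in V$ the section $\lambda(v)$ generates $L_0[1/p]$.
\end{lemma}

\begin{proof}
Otherwise $\lambda(v)$ vanishes at a maximal ideal of some $B[1/p]$, so
$\lambda_x(v)=0$ for some $K$ and some $x\in\CM(O_K)$. Choose a non-zero linear
form $\mu$ on $V$ with $\mu(v)=0$. The transvections
$g_c(w)=w+c\mu(w)v$, for $c\in F$, lie in $G$ and satisfy
$\lambda_x\circ g_c^{-1}=\lambda_x$. By \eqref{e:equi} and Lemma~\ref{l:inj} they
fix $x$. Then they all stabilize the lattice $\Lambda_0$ of the reduction of $x$.
This is impossible, since they form an unbounded group.
\end{proof}

The local ring of $\CM$ at the generic point of $Z_\eta$ is a discrete valuation
ring with uniformizer $\varpi$. Let $\ord_\eta$ be its valuation, normalized by
$\ord_\eta(\pi)=1$. Using a local generator of $L_0$, we also apply it to sections
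of $L_0[1/p]$. For $0\neq v\in V$ let $\nu_\eta(v)$ be the largest integer $m$ with
$v\in\pi^m\eta$.

\begin{lemma}\label{l:order}
For non-zero $v,w\in V$ we have
\[
 \ord_\eta\bigl(\lambda(w)/\lambda(v)\bigr)=\nu_\eta(w)-\nu_\eta(v).
\]
\end{lemma}

\begin{proof}
The subgroup $\GL(\eta)$ of $G$ preserves $Z_\eta$. By \eqref{e:equi} the function
$v\mapsto\ord_\eta\lambda(v)-\nu_\eta(v)$ is invariant under $\GL(\eta)$. It is
also invariant under multiplication by $\pi$. Since $\pi^\BZ\GL(\eta)$ is
transitive on $V\smallsetminus\{0\}$, the function is constant.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

For a simplex $\Delta$ let $\CM_\Delta\subset\CM$ be the open formal subscheme
obtained by removing the components $Z_\eta$ with $\eta\notin\Delta$. Its points
are the $x$ with $\Delta_x\subset\Delta$. These open sets cover $\CM$.

\begin{proposition}\label{p:theta}
The map $\lambda$ defines a morphism $\theta\colon\CM\to\hat\Omega$ with
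$\theta^{-1}(\hat\Omega_\Delta)=\CM_\Delta$ for all $\Delta$. It is finite, and
injective on $O_K$-points for every finite extension $K$ of $\breve E$.
\end{proposition}

\begin{proof}
Since $\CM$ is flat with reduced special fiber, a section of $\CO_\CM[1/p]$ over an
open set lies in $\CO_\CM$ as soon as it has non-negative order along each
component meeting that set.

Let $\Delta=(\eta_j)$, let $v\in\eta_j\smallsetminus\eta_{j-1}$ and let
$0\neq w\in\eta_j$. Every member of $\Delta$ which contains $v$ contains $w$, so
$\nu_\eta(w)\ge\nu_\eta(v)$ for all $\eta\in\Delta$. By Lemmas~\ref{l:unit}
and~\ref{l:order}, $\lambda(w)/\lambda(v)$ is a regular function on $\CM_\Delta$.
Thus $\lambda(\eta_j)$ spans an invertible $\CO_{\CM_\Delta}$-submodule
$\CL_j\subset L_0[1/p]$, generated by any such $\lambda(v)$. By (c) this defines
$\theta_\Delta\colon\CM_\Delta\to\hat\Omega_\Delta$.

The inclusion $\CL_j\subset\CL_{j+1}$ is given by the function
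$\lambda(v)/\lambda(v')$, where $v'\in\eta_{j+1}\smallsetminus\eta_j$. The only
member of $\Delta$ containing $v$ but not $v'$ is $\eta_j$. Hence this function has
order one along $Z_{\eta_j}$ and order zero along the other components of
$\CM_\Delta$. So it vanishes on $Z_{\eta_j}$ and is a unit elsewhere. For
$\Delta'\subset\Delta$ it follows that
$\theta_\Delta^{-1}(\hat\Omega_{\Delta'})=\CM_{\Delta'}$, and on this set
$\theta_\Delta=\theta_{\Delta'}$. The $\theta_\Delta$ therefore glue to a morphism
$\theta$ with $\theta^{-1}(\hat\Omega_\Delta)=\CM_\Delta$.

In particular $\Delta_x$ is constant on the fibers of $\theta$. By
Proposition~\ref{p:comp}, the restriction of $\theta$ to the projective variety
$Z_\eta$ has finite fibers. As $\hat\Omega$ is separated, this restriction is finite. The
special fiber of $\CM_\Delta$ is the union of finitely many closed subschemes
$Z_\eta\cap\CM_\Delta$, so it is finite over that of $\hat\Omega_\Delta$. Both
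formal schemes are $\varpi$-adic, hence $\theta$ is finite.

Finally, for $x\in\CM_\Delta(O_K)$ the period of $x$ is the kernel of
$\eta_0\otimes K\to x^*\CL_0\otimes K$, which depends only on $\theta(x)$. The
injectivity now follows from Lemma~\ref{l:inj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We show that $\theta$ is an isomorphism. Let $\Delta$ be maximal. Then
$\CM_\Delta=\Spf B$ for a finite $R_\Delta$-algebra $B$, and $B\neq0$ because
$\CM_\Delta$ contains the generic point of $Z_\eta$ for $\eta\in\Delta$. By
Proposition~\ref{p:local}, $B$ is a product of normal domains of dimension
$n=\dim R_\Delta$. So $B$ is torsion free over $R_\Delta$, of some rank
$\delta\ge1$.

Since $B$ is reduced and $\breve E$ has characteristic zero, $\Spec B$ is finite
\'etale of degree $\delta$ over a dense open subset of $\Spec R_\Delta[1/p]$. This
subset contains a maximal ideal, as affinoid algebras are Jacobson. Over a suitable
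finite extension $K$ of $\breve E$ we thus find a point of $\hat\Omega_\Delta(O_K)$
with $\delta$ preimages in $\CM(O_K)$. Proposition~\ref{p:theta} gives $\delta=1$.
Hence $B$ is a finite extension of $R_\Delta$ inside its fraction field, and
$B=R_\Delta$ because $R_\Delta$ is normal.
\end{proof}

\begin{remark}
By construction, $\theta$ is $G$-equivariant and induces the period morphism on
generic fibers.
\end{remark}

\section{The Lubin--Tate variant}\label{s:LT}

Now consider $p$-divisible groups of height $nd$ with an action of $O_F$. Impose
the Kottwitz condition
$\mathrm{char}(x\mid\Lie X)=\prod_\varphi(T-\varphi(x))^{r_\varphi}$ for
$x\in O_F$, and condition (E) with $\bigwedge^2$ in place of $\bigwedge^{n+1}$. Fix an
isoclinic group $\BX$ of this kind over $k$, and define $\CM^F_r$ as before. We
recover \cite[Thm.~2.9]{RZ}.

\begin{theorem}
There is an isomorphism $\CM_r^F\simeq\Spf O[[t_1,\dots,t_{n-1}]]$.
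\end{theorem}

\begin{proof}
At first replace the Kottwitz condition by its consequence
$\rank\Lie_\psi X=\sum_{\varphi|\psi}r_\varphi$. In the proof of Lemma~\ref{l:eis}
the ranks of $P/\alpha P$ and $P/\Fil$ are now $m=an$ and $m+1$. The same argument
identifies the possible Hodge filtrations with the invertible quotients of $H$,
which now has rank $n$. The proof of Proposition~\ref{p:local}, with
$\BM=\BP^{n-1}_O$, shows that the completed local rings are
$O[[t_1,\dots,t_{n-1}]]$. The Kottwitz condition then follows from \eqref{e:lie} as
in Corollary~\ref{c:kott}.

It remains to see that there is only one $k$-point. Let $\Lambda^0$ be the
$\psi_0$-part of the Dieudonn\'e module of $\BX$. As in section~\ref{s:points}, a
$k$-point is determined by a $\sV_F$-stable lattice $\Lambda\subset\Lambda^0[1/p]$
with $[\Lambda:\Lambda^0]=0$. Since $\BX$ is isoclinic and
$[\Lambda^0:\sV_F\Lambda^0]=1$, the operator $\sV_F$ is topologically nilpotent.
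Let $j$ be maximal with $\Lambda\subset\sV_F^j\Lambda^0$. Then
$\Lambda+\sV_F^{j+1}\Lambda^0=\sV_F^j\Lambda^0$, and iterating gives
$\Lambda=\sV_F^j\Lambda^0$. The condition on the index forces $j=0$.
\end{proof}

\begin{remark}
That $\BX$ is isoclinic expresses that the datum is basic, as is assumed in the
introduction of \cite{RZ}. For $A=\emptyset$ it is equivalent to $\BX$ being
formal. For $A\ne\emptyset$ it has to be required explicitly, since then
$\sV^f=\pi^a\sV_F$ is topologically nilpotent whatever the slopes of $\sV_F$.
\end{remark}

\end{document}
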